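\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\dkh}{d_{\mathit{Kh}}}
\newcommand{\ds}{d_{\sharp}}
\newcommand{\eu}{\mathsf e}

\title{Homogeneity of the instanton differential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

A diagram $D$ of an oriented link $K$ gives rise to two differentials on the same group $C$. The first is Khovanov's differential $\dkh$ for the mirror image of $D$. It has bidegree $(1,0)$ for the cohomological grading $h$ and the quantum grading $q$. The second, $\ds$, was constructed by Kronheimer and Mrowka \cite{KM-unknot,KM-filt} by counting singular instantons, and its homology is $I^\sharp(K)$. We say that a linear map has \emph{order $\ge(s,t)$} if all its components have bidegree $(i,j)$ with $i\ge s$ and $j\ge t$. The \emph{leading term} of a map of order $\ge(0,0)$ is its component of bidegree $(0,0)$.

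The main theorem of \cite{KM-filt} is that $\ds-\dkh$ has order $\ge(1,2)$. The proof allows $\ds$ a component of bidegree $(i,j)$ whenever $i$ is positive and odd and
\begin{equation}\label{eq:allowed}
 j-i\in\{-1,3,7,\dots\}.
\end{equation}
Here $i-1$ is the dimension of a family of metrics, and $j-i+1$ is eight times the action of the instantons being counted. We shall show that over the rationals this two-parameter set of bidegrees can be cut down to a single ray.

\begin{theorem}\label{thm:main}
For every link diagram there is an automorphism $\phi$ of $C\otimes\Q$, of order $\ge(0,0)$ and with leading term $1$, such that
\begin{equation}\label{eq:main}
 \phi^{-1}\ds\phi=\dkh+d_5+d_9+\cdots,
\end{equation}
where $d_{4k+1}$ is homogeneous of bidegree $(4k+1,8k)$. The same holds for the reduced complex, which computes $I^\natural(K;\Q)$.
\end{theorem}

In particular the order $(1,2)$ improves to $(5,8)$. Moreover, the differential \eqref{eq:main} is homogeneous of degree $-2$ for the grading $\delta=q-2h$.

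\begin{corollary}\label{cor:ss}
Over $\Q$, the pages of the spectral sequence from Khovanov homology to instanton homology are bigraded. For the filtration by $h$, the differential on page $r$ vanishes unless $r\equiv1\pmod 4$, and it has bidegree $(r,2r-2)$. The spectral sequences of the filtrations by $ah+bq$, for $a,b\ge0$ not both zero, are all the same up to renumbering.
\end{corollary}

\begin{corollary}\label{cor:grading}
The grading $\delta$ induces a $\Z$-grading on $I^\sharp(K;\Q)$. The isomorphism types of this graded group, and of the bigraded pages $(E_r,d_r)$ for $r\ge2$, are invariants of $K$.
\end{corollary}

The $(4,5)$ torus knot shows that the bound $(5,8)$ is attained, and that the theorem cannot be stated with integer coefficients.

\begin{proposition}\label{prop:example}
In the reduced theory for $T(4,5)$, the only higher differential over $\Q$ goes from bidegree $(4,17)$ to bidegree $(9,25)$. Over $\Z$, no differential of the form \eqref{eq:main} has homology $I^\natural(T(4,5))$.
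\end{proposition}

We do not know whether Theorem~\ref{thm:main} holds over $\Z[\frac12]$.

The closest earlier work is that of Lobb and Zentner \cite{LZ}. They showed that the higher differentials lower $\delta$ for three-stranded pretzel knots, and they narrowed the differential for $T(4,5)$ to two candidates. They also pointed out that different filtrations $ah+bq$ might give different spectral sequences. The functoriality of the spectral sequence has been studied in \cite{BHL,ISST}. Dowlin's spectral sequence to knot Floer homology \cite{Dowlin} is $\delta$-homogeneous, so Theorem~\ref{thm:main} is what one would expect if the two spectral sequences agree. The recent preprints \cite{BLSY,SHI} compare the instanton and Heegaard Floer groups themselves; we make no use of such a comparison.

The proof follows a strategy that Abouzaid and Smith \cite{AS}, using a criterion of Seidel, applied to symplectic Khovanov homology: a grading is obtained from a derivation of an $A_\infty$ refinement of Khovanov's arc algebra \cite{Kh}. Our refinement is defined by instantons and is not formal. (For related categories see the work of Gong and Honda \cite{Gong}, and \cite{HHHK}.) The obstruction to the derivation is a Hochschild class, which for Fukaya categories is studied in \cite{Kim}. We express it in terms of the class $\alpha$ in the instanton homology ring of a marked sphere. This is a gauge-theoretic version of the symplectic formula for the Kodaira--Spencer class \cite{PS}. Street's relations \cite{Street}, together with the flip symmetries of \cite{KM-surfaces}, show that the obstruction is semisimple. It is also topologically nilpotent, so it vanishes.

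Section~\ref{sec:flips} uses the flips to control the $q$-filtration, and transfers the cube of resolutions to $S^1\times S^2$. The $A_\infty$ category is constructed in section~\ref{sec:polygons}, and the obstruction is shown to vanish in sections \ref{sec:punctures} and~\ref{sec:euler}. Section~\ref{sec:diagrams} carries the derivation over to the cube. The theorem and its corollaries are proved in section~\ref{sec:proofs}, and the last section treats the torus knot.

\section{Unlinks and flips}\label{sec:flips}

The unreduced complex of $D$ is the reduced complex of $D$ with an extra marked circle. We therefore treat only the reduced theory, and still write $(C,\ds)$ for its complex. Coefficients are rational unless we say otherwise, and we ignore overall shifts of gradings. Singular loci are orbifold loci of order $2$, and connections are taken modulo the determinant-$1$ gauge group. We use the transversality, compactness and gluing results of \cite{KM-yaft,KM-unknot} for families of metrics broken along admissible $3$-orbifolds.

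Cutting $D$ at its base point gives a \emph{long diagram}, which can be spliced into a strand of the singular set of a $3$-orbifold. We use two such backgrounds. One is the Hopf link in $S^3$, with the bundle which defines $I^\natural$. The other is $S^1\times\Sigma_-$ with $w_2=0$, where $\Sigma_-$ is a sphere with three orbifold points $p_0,y,y'$; here we splice into $S^1\times p_0$. This second orbifold has two flat connections, and its instanton homology is the ring
\[
 Z_-=\Q[\alpha]/(\alpha^2-1),
\]
with $\alpha$ in degree $2$ modulo $4$ (see section~\ref{sec:punctures}).

By an \emph{unlink} $Y$ we mean the result of splicing a crossingless long diagram into either background. The closed components of the diagram are the \emph{free circles} of $Y$, and the remaining component becomes the \emph{marked circle}. If there are $p$ free circles, the flat connections form one or two Morse--Bott copies of $(S^2)^p$.

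Our cobordisms will have one outgoing unlink and possibly several incoming ones. Each is obtained by inserting into a background cobordism a surface $S$ which can be drawn in $P\times\ell$, where $P$ is a sphere with holes and $\ell$ is an interval. The cobordisms $S_{vu}$ in the cube of a diagram are examples, with $P$ a cylinder. One component of $S$ contains all the marked circles, and we call the other components \emph{free}.

A free circle or free component bounds a region modulo $2$. The \emph{flip} along it is the operation of tensoring connections with the real line bundle dual to that region. Flips do not change the $SO(3)$ connection. On $(S^2)^p$ they act by the antipodal maps of the factors, hence freely.

We choose all perturbations to be invariant under flips. This amounts to enlarging the gauge group, as in \cite[section 5]{KM-unknot}, and it does not obstruct transversality. Indeed, if the perturbation on $Y$ is small then the flips of $Y$ act freely on the critical points. By unique continuation, no flip of $Y$ fixes a slice of a solution on an end modelled on $Y$. So the gradients of invariant holonomy functions are dense in the tangent space at each such slice, and the usual argument applies with secondary perturbations on a collar of the outgoing end.

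The flip along a free circle $o$ lifts to an automorphism $\iota_o$ of the Floer complex $C(Y)$, unique up to sign. Suppose that lifts have been chosen, and let $S'$ be a free component of a cobordism. The flip along $S'$ multiplies the $I$-orientation of the cobordism by a sign $\varepsilon(S')$. This sign is invariant under isotopy and multiplicative under composition. Any map $f$ defined by counting solutions over a family of metrics, with flip-invariant weights, satisfies
\begin{equation}\label{eq:equivariant}
 \Bigl(\prod_{o\subset\partial_{\rm out}S'}\iota_o\Bigr)f
 =\varepsilon(S')\,f\,\Bigl(\prod_{o\subset\partial_{\rm in}S'}\iota_o\Bigr).
\end{equation}
We fix the lifts by requiring $\varepsilon=+1$ for the birth of a circle. The cobordism giving birth to all the free circles then shows that the $\iota_o$ are commuting involutions.

A birth followed by a death is a cylinder containing a small unknotted sphere. Over each constant trajectory its moduli space is a regular copy of $S^2$, on which the flip is antipodal. So $\varepsilon=-1$ for this sphere, and hence also for a death.

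We grade $C(Y)$ by the eigenvalues of the operator
\[
 Q=1+\sum_o\iota_o .
\]
The Floer differential preserves $Q$.

\begin{lemma}\label{lem:order}
A map which satisfies \eqref{eq:equivariant} for every free component of $S$ has order $\ge\chi(S)$ with respect to $Q$.
\end{lemma}

\begin{proof}
Consider a non-zero block of $f$ between simultaneous eigenspaces of the flips, and assign the eigenvalue $+1$ to each marked circle. Let $S'$ be a component of $S$, of genus $g$ and with $r$ boundary circles. Let $m$ be the number of its incoming circles with eigenvalue $-1$ plus the number of its outgoing circles with eigenvalue $+1$. Its contribution to the change in $Q$ is
\[
 2m-r=\chi(S')+2(m+g-1).
\]
So we need $m+g\ge1$. For the marked component, the outgoing marked circle gives $m\ge1$. Suppose that $S'$ is free, of genus $0$, with $b$ outgoing circles. Capping it off by births and deaths gives an unknotted sphere. This sphere is split from the rest of the singular set, because it can be lifted off $P\times\ell$. Hence $\varepsilon(S')(-1)^b=-1$, and \eqref{eq:equivariant} says that $m$ is odd.
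\end{proof}

On a cube of resolutions $\bigoplus_v C(Y_v)$ we put $h=-|v|$ and $q=Q-|v|$. By the lemma, the cube differential has order $\ge0$ for $q$. For each unlink, choose a flip-equivariant contraction of $C(Y)$ onto its homology $I(Y)$. Homological perturbation then transfers cubes, maps of cubes and $A_\infty$ structures to the groups $I(Y)$. The contractions preserve $Q$, so orders are preserved. We call this passing to the \emph{minimal model}.

\begin{lemma}\label{lem:good}
In the Hopf link background, the invariant data and contractions can be chosen so that there is an isomorphism from $(C,\ds)$ to the minimal model of the cube, of order $\ge(0,0)$ and with invertible leading term.
\end{lemma}

\begin{proof}
The complex $(C,\ds)$ is defined using perfect Morse functions on $(S^2)^p$, which are not invariant. Let $C'=\bigoplus C'_v$ be a cube defined by small invariant perturbations. Give its generators a second grading $Q'$ using the Morse index on $(S^2)^p$, as in \cite[section 2]{KM-filt}, and let $q'=Q'-|v|$.

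The dimension formula proved there does not require the indices to be even. It says that a solution which is rigid in a family of dimension $j$ changes $q'$ by $j+8\kappa$, where $\kappa\ge0$ is its topological action. So the continuation map $C\to C'$ has order $\ge0$ for $q'$, as do the components of the differential between distinct vertices. The differential of $C'_v$ is the Morse differential, of degree $-1$, plus terms of positive degree.

Choose an equivariant graded contraction for the Morse differential, and correct it for the other terms by the perturbation lemma. No differential remains on $H_*((S^2)^p)$, by parity. We obtain an equivariant contraction of $C'_v$ onto this group, all of whose maps have order $\ge0$ for $Q'$. The flips fix the fundamental class and act as the antipodal maps do, so $Q=Q'$ on $H_*((S^2)^p)$.

The continuation map followed by the projection to the minimal model therefore has order $\ge(0,0)$. It is an isomorphism at each vertex. The two sides have the same bigraded dimensions, so its leading term is invertible.
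\end{proof}

Recall from \cite[section 8]{KM-unknot} that in the Hopf link background $I(Y)$ has a basis in which each free circle is labelled $v_+$ or $v_-$. A disk creates $v_+$ and a punctured torus creates $2v_-$, and planar cobordisms act by the maps of reduced Khovanov homology. Each basis element is an eigenvector of $\iota_o$, by \eqref{eq:equivariant}. The eigenvalue is $+1$ if $o$ is labelled $v_+$. It is $-1$ if $o$ is labelled $v_-$, since the death of $o$ is non-zero on such an element. So $Q$ is the usual grading.

\begin{lemma}\label{lem:transfer}
In the background $S^1\times\Sigma_-$, the homology of an unlink is its reduced Khovanov group tensored with $Z_-$, and planar cobordisms act by Khovanov's maps. There is an isomorphism from $(C,\ds)\otimes Z_-$ to the minimal model of the cube in this background. It has order $\ge(0,0)$, and its leading term is invertible and $Z_-$-linear.
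\end{lemma}

\begin{proof}
We first construct a cobordism between the backgrounds. Let $V$ be the Klein four-group, acting on $\mathbb{CP}^2$ by changes of sign of the coordinates. The quotient is $\mathbb{CP}^2$, singular along three lines. Blow up a general point of the quotient to obtain a fibration with general fiber $\Sigma_-$. Remove a neighborhood of one general fiber, and balls around the three points where the lines meet. This leaves a cobordism $W_0$ from three Hopf links to $S^1\times\Sigma_-$.

The $V$-cover of $W_0$ is the complement of three balls and a conic fiber in the four-fold blow-up of $\mathbb{CP}^2$. It is simply connected because the fibration has a section, and it has $b^+=0$. So $W_0$ has exactly one flat $SO(3)$ connection with non-trivial meridional holonomy, given by $V\subset SO(3)$, and this connection is regular of index $0$. Its bundle restricts to the required bundles on the ends. Its stabilizer $V$ permutes transitively the four choices of signs in a lift to $SU(2)$, so it gives a single point modulo determinant-$1$ gauge transformations. Any other solution of index $0$ would also have action $0$. So the invariant of $W_0$ is one of the two generators of $Z_-$, up to sign. Being homogeneous and non-zero, it is invertible.

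Remove a second fiber to obtain $W$. Feeding generators into two of the Hopf link ends, we get an isomorphism $I^\natural(\text{unknot})\otimes Z_-\to Z_-$. Now splice a long diagram along a path in the singular set, running from the remaining Hopf link to the outgoing strand $S^1\times p_0$. For a crossingless diagram $L$ with $p$ free circles, we obtain a $Z_-$-linear map
\[
 I^\natural(L)\otimes Z_-\longrightarrow I(Y),
\]
which commutes with cobordisms of $L$ up to sign. It is injective, because the basis elements on the left are detected by capping off the free circles with disks and punctured tori. It is surjective because the Morse--Bott bound gives $\dim I(Y)\le2^{p+1}$.

To fix signs, we orient planar surfaces by the checkerboard rule and use the homology orientation coming from the complex structure on $P\times S^2$. Cobordism maps then compose without sign ambiguity \cite{KM-yaft}. Their matrix entries are determined by the values of closed components and of handles on the marked strand. By the comparison just made, all these values vanish except that of the torus, which is $\theta=\pm2$. Cutting a neck of the torus by means of the dual bases gives $\theta=(\theta+\theta)/\theta=2$. So the maps are Khovanov's.

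Finally, put the saddles of the cube at arbitrary times along the path in $W$. As in \cite[section 5]{KM-filt}, this gives a chain map of cubes. It has order $\ge(0,0)$ by Lemma~\ref{lem:order}, and on the homology of each vertex it is the graded isomorphism above. Pass to minimal models and compose with the map of Lemma~\ref{lem:good}.
\end{proof}

\section{Polygons}\label{sec:polygons}

Fix $n\ge2$, and regard $\ell$ as an arc in $S^2\setminus\{y,y'\}$ containing $p_0$. Let $\Sigma_+$ be the sphere with orbifold points $y$, $y'$ and $p_1,\dots,p_{2n-1}\in\ell$. A \emph{tangle} $T$ will be a diagram in $[0,1]\times\ell$ with endpoints $(0,p_0)$ and $(1,p_i)$, $1\le i\le2n-1$. Together with the strands $[0,1]\times\{y,y'\}$, it makes $[0,1]\times S^2$ into an orbifold cobordism $N_T$ from $\Sigma_-$ to $\Sigma_+$. A \emph{matching} is a tangle with no crossings and no closed components; we fix one in each isotopy class. The orbifold
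\[
 Y(T,T')=\bar N_T\cup N_{T'}
\]
is $S^1\times\Sigma_-$ with the long diagram $\bar TT'$ spliced in, where the bar denotes reflection.

Let $\Delta$ be a disk with $k+1$ boundary punctures, with its sides $\partial_i\Delta$ labelled by matchings $a_0,\dots,a_k$. Put
\[
 X_\Delta=(\Delta\times\Sigma_+)\ \cup\ \bigcup_i(\partial_i\Delta\times N_{a_i})\ \cup\ (\bar\Delta\times\Sigma_-).
\]
This is a cobordism from the unlinks $Y(a_{i-1},a_i)$ to $Y(a_0,a_k)$. Its underlying manifold is $P\times S^2$, where $P$ is the double of $\Delta$. We call $\Delta$ the \emph{front} of $P$ and $\bar\Delta$ the \emph{back}. The singular set consists of $P\times\{y,y'\}$ and a surface $S\subset P\times\ell$ with $\chi(S)=-n(k-1)$.

Letting $\Delta$ vary in the associahedron gives a family of metrics of dimension $k-2$. For this family and the later ones, we choose metrics and perturbations by induction on dimension, extending those which gluing prescribes near the boundary, as in \cite{Seidel}. Every face corresponds to a cut along a separating admissible $3$-orbifold. There are no reducible solutions, because the limits are irreducible. A bubble lowers the dimension by at least $4$, and we shall use only moduli spaces of dimension at most $3$, so there is no bubbling.

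We orient moduli spaces as in Lemma~\ref{lem:transfer}. Filling in the ends of $X_\Delta$ gives an orientable surface in $S^2\times S^2$, for which all $SU(2)$ moduli spaces have even dimension. So the Floer complexes have $\Z/2$ gradings, with even homology, for which a family of dimension $j$ defines a map of parity $j$. Counting rigid solutions therefore defines the operations $\mu^k$ of a $\Z/2$-graded $A_\infty$ category, with $\mu^1$ the Floer differential and
\[
 \hom(a,b)=C(Y(a,b)),\qquad q=Q-n.
\]
By Lemma~\ref{lem:order}, every $\mu^k$ has order $\ge0$ for $q$.

We need one more symmetry. Let $\tau$ be the operation of tensoring with the real line bundle, pulled back from $S^2\setminus\{y,y'\}$, which has holonomy $-1$ around $y$ and $y'$. It acts on $(S^2)^p$ by rotations, so it has fixed points. To avoid equivariant transversality, we let $\cA$ be the category with \emph{two} objects for each matching, and let $\tau$ interchange the two copies. Then $\tau$ acts freely on the labellings of $\Delta$, and we can require it to carry the data for each labelling to the data for its image.

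Let $\bar H$ be Khovanov's arc algebra on $2n$ points \cite{Kh}, reduced at $p_0$ and viewed as a category. Thus $\bar H(a,b)$ is the free module on a generator $1_{ab}$ over $\Q[x_o]/(x_o^2)$, with one variable of degree $-2$ for each free circle of $\bar ab$. The variable of the marked circle is set to zero.

\begin{lemma}\label{lem:arc}
The homology of $\hom(a,b)$ is $\bar H(a,b)\otimes Z_-$, with its usual product and grading. The symmetry $\tau$ is a strict automorphism of $\cA$ which preserves $q$ and induces the identity on these groups.
\end{lemma}

\begin{proof}
For $k=2$, sweep out $P$ so that its saddle point lies in the back. This expresses $X_\Delta$ as the pair-of-pants product for $S^1\times\Sigma_-$, carrying the free circles along, followed by one planar saddle for each unmarked arc of $a_1$. The first map concatenates basis elements and multiplies in $Z_-$. The others are given by Lemma~\ref{lem:transfer}. The composite is Khovanov's product.

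Normalize the lifts of $\tau$ to preserve the orientations of $D^2\times\Sigma_-$ and of births. A rotation preserves the orientation of $S^2$, so $\tau$ preserves the orientation of a death as well. A merge, a split or a pair of pants becomes a cylinder on composing with these cobordisms, so its orientation is preserved too. Hence $\tau$ commutes with all the $\mu^k$. It also commutes with the flips and with $\alpha$, and it fixes the classes created by disks and punctured tori.
\end{proof}

\section{Interior punctures}\label{sec:punctures}

Let $Z=I(S^1\times\Sigma)$, where $\Sigma$ is a sphere with $2m+1\ge3$ orbifold points. The pair of pants makes $Z$ a commutative ring, whose unit is the invariant of $D^2\times\Sigma$. It is generated by an element $\epsilon$ with $\epsilon^2=1$, the class $\alpha=-\frac14p_1^{\rm orb}/[\Sigma]$, and a class $\sigma_p$ for each orbifold point $p$. We use the following facts, due to Street \cite{Street}. See also \cite{XZ} and \cite[sections 2--5]{KM-rel}, where $\sigma_p$ is written $\delta_p$.
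\begin{enumerate}
\item[(a)] The element $\sigma_p^2$ is nilpotent and independent of $p$.
\item[(b)] The eigenvalues of $\alpha$ are the $2m$ odd integers of absolute value at most $2m-1$.
\item[(c)] The generators satisfy a relation, a deformed Mumford relation, which is monic of degree $m$ in $\alpha$.
\end{enumerate}
Furthermore, $Z$ can be computed from a Floer complex with zero differential.

Let $\Gamma$ be the group of real line bundles on the complement of the orbifold points; its elements correspond to even sets of such points. It acts on $Z$ by flips, normalized to fix $1$. A flip fixes $\alpha$ and changes the sign of $\sigma_p$ exactly when $p$ belongs to the set \cite[section 2.3]{XZ}.

We write $Z_\pm$ for the ring of $\Sigma_\pm$. The flips of $X_\Delta$ restrict trivially to $\Sigma_-$. On $\Sigma_+$ they restrict to elements of the group $G$ of even subsets of $\{p_1,\dots,p_{2n-1}\}$. We let $G$ act trivially on $Z_-$. Note that $\alpha$ and $\sigma_y$ are $G$-invariant.

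\begin{lemma}\label{lem:relation}
Let $F(t)=\prod(t-j)$, the product being over the odd integers $j$ with $|j|\le2n-1$. Then $F(\alpha)=\sigma_yz$ for some $z\in Z_+^G$.
\end{lemma}

\begin{proof}
Here $m=n$. Let $J$ be the ideal generated by all the $\sigma_p$. By (c), $Z_+/J$ has dimension at most $2n$. Since $J$ is nilpotent, $\alpha$ still has $2n$ distinct eigenvalues on the quotient. Thus $Z_+/J=\Q[\alpha]/(F)$, and $Z_+$ is generated by $\alpha$ and the $\sigma_p$.

So $F(\alpha)$ is a linear combination of monomials in these generators, each involving some $\sigma_p$. Average this identity over $\Gamma$. In a surviving monomial the exponents of the $\sigma_p$ are all odd or all even. Using (a) in the second case, we see that the monomial is divisible by $\sigma_y$. Hence $F(\alpha)=\sigma_yz$, and we may average $z$ over $G$.
\end{proof}

Let $CC$ be the complex of Hochschild cochains of $\cA$ which have order $\ge0$ for $q$. Let $\cE$ be the differential algebra of those endomorphisms of the diagonal $A_\infty$ bimodule which have order $\ge0$. An element of $\cE$ is a collection of multilinear maps with a distinguished input, $r$ inputs to its left and $s$ to its right. We call $r+s$ the \emph{length}. Both complexes are complete for their filtrations by length.

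There is a chain map $\Psi:CC\to\cE$ which inserts a cochain to the left of the distinguished input:
\[
 \Psi(\gamma)=\sum\pm\,\mu(\dots,\gamma(\dots),\dots,\underline x,\dots).
\]
It is a quasi-isomorphism, by the usual argument \cite[section 2]{Ganatra}. Indeed, $\mu^1$ preserves $q$ and the homology category is graded and unital. So the second page of each length spectral sequence is the part of $HH^*(H(\cA))$ of non-negative $q$-degree, and $\Psi$ induces the standard identification of the two.

\begin{proposition}\label{prop:closed-open}
There are multiplicative linear maps $\Phi_\pm:Z_\pm^G\to H^{\rm even}(\cE)$ which commute with $\tau$. The image of $\Phi_+$ commutes with the image of $\Phi_-$.
\end{proposition}

\begin{proof}
We adapt the two-pointed closed-open map of \cite{Ganatra}. In each disk $\Delta$ with a distinguished input, choose a line from that input to the output. We make the choices compatibly with gluing, so that the line runs down the middle of every end or neck which it meets. Let $\lambda_+$ and $\lambda_-$ be its copies in the front and back of $P$. Puncturing $P$ at a variable point of $\lambda_\pm$ gives a family of dimension $r+s$, with an extra incoming end $S^1\times\Sigma_\pm$.

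Fix data on $S^1\times\Sigma_\pm$ for which the differential is zero. These data need not be invariant. We therefore label the puncture by an element $g\in\Gamma$, and use the image of the data under $g$. For each label, continuation identifies the Floer complex with $Z_\pm$. The flips of $X_\Delta$, and $\tau$, act on the labels, and we choose the remaining data equivariantly.

With $z\in Z_\pm$ as the input at the puncture, the count of rigid solutions is a bimodule endomorphism $\Phi_g(z)$. The faces of the family show that it is closed. Let $\Phi_\pm(z)$ be its average over $g$. If $z$ is $G$-invariant, the average satisfies \eqref{eq:equivariant}. The signs are the same as for $X_\Delta$, because our normalization makes the flips preserve the orientation of $D^2\times\Sigma_\pm$. So $\Phi_\pm(z)\in\cE$ by Lemma~\ref{lem:order}. In the same way, $\tau\Phi_\pm(z)=\Phi_\pm(\tau z)$.

Next take two punctures in a fixed order on the same line, with labels $g,g'$ and inputs $z,z'$. When they collide, a pair of pants splits off, whose output we label $g$. The group $\Gamma$ acts freely on the labels, so the data on the pair of pants can be chosen equivariantly. When a neck separates the punctures, we see the composite $\Phi_g(z)\Phi_{g'}(z')$. The remaining faces make up the bimodule differential. So this family is a homotopy from the composite to $\Phi_g(zz')$. For invariant $z$ and $z'$, its average over $(g,g')$ lies in $\cE$, which proves multiplicativity.

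Finally, take one puncture on each line. These cannot collide, and a neck can separate them in either order. The averaged count is a null-homotopy of the commutator.
\end{proof}

\begin{lemma}\label{lem:sigma}
We have $\Phi_+(\sigma_y)=0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:arc}, the functor which $\tau$ induces on $H(\cA)$ is isomorphic to the identity, by morphisms of degree $0$. So $\tau$ acts as the identity on the second page of the length spectral sequence of $\cE$. It follows from the comparison theorem for complete filtrations that $1+\tau$ is a quasi-isomorphism of $\cE$. But $1+\tau$ annihilates $\Phi_+(\sigma_y)$, because $\tau\sigma_y=-\sigma_y$.
\end{proof}

\begin{corollary}\label{cor:semisimple}
The element $u=\Phi_+(\alpha)-\Phi_-(\alpha)$ of $H(\cE)$ is annihilated by a non-zero polynomial with simple roots.
\end{corollary}

\begin{proof}
By Lemmas \ref{lem:relation} and~\ref{lem:sigma}, $\Phi_+(\alpha)$ is annihilated by $tF(t)$. The element $\Phi_-(\alpha)$ is annihilated by $t^3-t$. Both polynomials have simple rational roots, and the two elements commute. So the algebra which they generate is a finite product of copies of $\Q$.
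\end{proof}

\section{The Euler cocycle}\label{sec:euler}

The operations $t^{k-2}\mu^k$ satisfy the $A_\infty$ relations for every $t\ne0$. Their derivative at $t=1$ is the \emph{Euler cocycle} $\eu\in CC$, given by
\[
 \eu^k=(k-2)\mu^k\quad(k\ge1),\qquad \eu^0=0 .
\]

\begin{proposition}\label{prop:divisor}
With real coefficients, $8u=\pm[\Psi(\eu)]$ in $H(\cE)$.
\end{proposition}

\begin{proof}
\emph{Step 1: the action.} For a solution $A$ on $X_\Delta$, let $\kappa(A)=\frac1{8\pi^2}\int\operatorname{tr}(F_A\wedge F_A)$. The index of $A$ is $8\kappa(A)$, plus contributions from the limits, plus a topological term. The last is a linear combination of the Euler characteristic and signature of $P\times S^2$, and the Euler characteristic and self-intersection of the singular set. We compute the self-intersection of $S$ with the framing normal to $\ell$. The signature and self-intersection then vanish, and both Euler characteristics are fixed multiples of $k-1$. So the topological term can be absorbed into the contributions of the limits, and
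\[
 \operatorname{ind}A=8\kappa(A)+\sum_{i=1}^k\eta(\beta_i)-\eta(\beta_0).
\]
Here $\beta_1,\dots,\beta_k$ are the incoming limits, $\beta_0$ is the outgoing limit, and $\eta$ is a real, flip-invariant function on critical points.

Let $\mathsf k\in CC$ be defined like $\mu$, but counting each solution with weight $\kappa(A)$. The solutions counted by $\mu^k$ have index $2-k$. So $8\mathsf k+\eu$ is, up to sign, the coboundary of the diagonal operator $\eta$, which preserves $q$. It remains to show that $u=\pm[\Psi(\mathsf k)]$.

\emph{Step 2: a divisor for $\alpha$.} Let $\cL$ be the Chern--Simons line bundle over the connections on $\Sigma_\pm$. We take its level $l$ sufficiently divisible that it is equivariant for all automorphisms of the orbifold $SO(3)$ bundle, and that $l\kappa$ is integral on closed orbifolds. Its Chern class is $l\alpha$. A connection on $[t_0,t_1]\times\Sigma_\pm$ determines, through its Chern--Simons integral, a unitary parallel transport between the fibers of $\cL$ at the two ends.

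For $p\in\lambda_\pm$, let $\cL_{A,p}$ be the fiber at the restriction of $A$ to $p\times\Sigma_\pm$. Choose sections $s_\pm(A,p)\in\cL_{A,p}$ which are flip-invariant, compatible with gluing, non-zero at the critical points, and transverse to zero on the moduli spaces. These are chosen inductively, in the same way as the perturbations. We allow $s_\pm$ to depend on the restriction of $A$ to a compact part of the piece containing $p$. We take this part large enough that the solutions are irreducible on it and are not fixed by any flip of that piece.

Count the pairs $(A,p)$ with $s_\pm(A,p)=0$, where $A$ lies in one of the $1$-dimensional moduli spaces for the families defining $\mu$. (Trajectories on a cylinder are taken modulo translation.) This gives a cocycle $\Theta_\pm\in\cE$.

Now stretch a neck around $p\times\Sigma_\pm$, deforming the data to those of Proposition~\ref{prop:closed-open} with label $g$, and deforming the section to one pulled back from $D^2\times\Sigma_\pm$. At the end of the deformation, the cut-down moduli spaces on $D^2\times\Sigma_\pm$ contribute the element $l\alpha\in Z_\pm$. The moduli spaces involved have dimension at most $3$ before they are cut down. Averaging over $g$ gives a homotopy in $\cE$, so
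\[
 [\Theta_\pm]=l\,\Phi_\pm(\alpha).
\]

\emph{Step 3: the homotopy.} The lines $\lambda_+$ and $\lambda_-$ divide $P$ into a left half and a right half. Let $\kappa_L(A)$ be the integral of the action density over the left half. Suppose that $s_\pm(A,p)\ne0$ for all $p$. Let $2\pi l\,w_\pm(A)$ be the total angle through which $s_\pm(A,p)$ turns, relative to parallel transport, as $p$ runs along $\lambda_\pm$. This is finite because $A$ converges exponentially on the ends.

The boundary of the left half is $\lambda_+-\lambda_-$, apart from pieces in the ends. By Stokes' theorem there is a universal choice of sign for which the real number
\[
 \nu(A)=w_+(A)-w_-(A)\pm\kappa_L(A)
\]
is determined modulo $1/l$ by the limits of $A$. Along a $1$-dimensional moduli space, therefore, $\nu$ is locally constant except for a jump of $\pm1/l$ at each zero of $s_+$ or $s_-$. The jumps add up to the matrix entries of $(\Theta_+-\Theta_-)/l$.

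The sum of the jumps is also the signed sum of the values of $\nu$ at the ends of the moduli space. There are three kinds of end.
\begin{enumerate}
\item[(i)] The solution breaks into $A_1$ and $A_2$ along a neck crossed by the two lines. Then $\nu$ tends to $\nu(A_1)+\nu(A_2)$.
\item[(ii)] A solution $A_2$ breaks off on the right. Then $\nu$ tends to $\nu(A_1)$.
\item[(iii)] A solution $A_2$ breaks off on the left. Then $\nu$ tends to $\nu(A_1)\pm\kappa(A_2)$.
\end{enumerate}
By transversality, $\nu$ is defined on every rigid solution, and it is flip-invariant. Counting rigid solutions with weight $\nu$ therefore gives an element $\mathsf n\in\cE$. The ends carry the signs of the $A_\infty$ relation. So the terms involving $\nu$ in (i)--(iii) add up to the differential of $\mathsf n$, and the remaining terms in (iii) add up to $\pm\Psi(\mathsf k)$. Thus $(\Theta_+-\Theta_-)/l$ is cohomologous to $\pm\Psi(\mathsf k)$.
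\end{proof}

\begin{proposition}\label{prop:exact}
The Euler cocycle is a coboundary in $CC$.
\end{proposition}

\begin{proof}
By Corollary~\ref{cor:semisimple}, we have $uf(u)=0$ for a polynomial $f$ with $f(0)\ne0$. Over $\R$, the class $u$ is represented by $\pm\Psi(\eu)/8$, which has no component of length $0$. So $f(u)$ is invertible, by a geometric series, and $u=0$. Since $\Psi$ is a quasi-isomorphism, $\eu$ has a real primitive. Applying a $\Q$-linear retraction $\R\to\Q$ to its matrix entries gives a rational one.
\end{proof}

We now pass to the minimal model $\cA'$. There is an $A_\infty$ quasi-isomorphism $I:\cA'\to\cA$ of order $\ge0$, whose linear term preserves $q$. It induces quasi-isomorphisms from the two Hochschild complexes to the complex of cochains of order $\ge0$ on $\cA'$ with values in $\cA$. The maps $t^{k-1}I^k$ form a functor between the rescaled structures. Differentiating at $t=1$ shows that the images of the two Euler cocycles are cohomologous. So Proposition~\ref{prop:exact} holds for $\cA'$.

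From now on we keep one object for each matching, and write $\mu$ for the minimal $A_\infty$ structure on
\[
 H=\bar H\otimes Z_-\cong\bar H\times\bar H .
\]
As $H$ is even, an odd Hochschild cochain has components only in odd lengths. We have thus found a cochain $B=(B^1,B^3,\dots)$, of order $\ge0$, whose Gerstenhaber bracket with $\mu$ is
\begin{equation}\label{eq:B}
 [B,\mu]=\eu .
\end{equation}

\section{From matchings to diagrams}\label{sec:diagrams}

Since $\eu^2=0$, the map $B^1$ is a derivation of $H$. So is its part $B^1_0$ of $q$-degree $0$. A derivation annihilates central idempotents, so $B^1_0$ acts separately on the two copies of $\bar H$.

\begin{lemma}\label{lem:derivation}
For any derivation $\partial$ of $\bar H$ of degree $0$, there are numbers $\rho$ and $t_a$ such that $\partial=\rho q+t_b-t_a$ on $\bar H(a,b)$.
\end{lemma}

\begin{proof}
By degree, $\partial1_{ab}=t_{ab}1_{ab}$ for some number $t_{ab}$. Let $U_{ab}$ be the span of the elements $x_o1_{ab}$. Multiplication by $1_{ab}$ gives surjections $U_{aa}\to U_{ab}\leftarrow U_{bb}$, which intertwine $\partial$ with $\partial-t_{ab}$.

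If $b'$ is obtained from $b$ by a saddle between the arcs $i$ and $j$, then
\[
 1_{bb'}1_{b'b}=x_i+x_j .
\]
So $x_i+x_j$ is an eigenvector, and its eigenvalue $t_{bb'}+t_{b'b}$ is symmetric in $b$ and $b'$. These elements span $U_{bb}$, because the variable of the marked arc is zero.

Take a matching $a$ in which all the arcs border one region. Then all the elements $x_i$ and $x_i+x_j$ are eigenvectors, so $\partial$ is a scalar $-2\rho$ on $U_{aa}$. Given any saddle between $b$ and $b'$, we may assume by symmetry that $\bar ab$ has more circles than $\bar ab'$. Then $i$ and $j$ lie on different circles of $\bar ab$, so $x_i+x_j$ has non-zero image in $U_{ab}$, and its eigenvalue is $-2\rho$. Hence $\partial=-2\rho$ on every $U_{bb}$.

After subtracting the derivation $\rho q$, we may suppose that $\partial$ is the scalar $t_{ab}$ on all of $\bar H(a,b)$, for every $a$ and $b$. For a saddle we have $1_{ab}1_{bb'}\ne0$, so $t_{ab'}-t_{ab}=t_{bb'}$ is independent of $a$. Any two matchings are connected by saddles. So for a fixed $a_0$, the difference $t_{ab}-t_{a_0b}$ is independent of $b$. Taking $b=a$ gives $t_{ab}=t_{a_0b}-t_{a_0a}$.
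\end{proof}

Let $\rho(n)$ be the number which the lemma associates with $B^1_0$ on the first copy of $\bar H$. It has been defined without reference to any link.

Say that a long diagram has an \emph{$n$-presentation} if it is planar isotopic to $\bar aT$, where $a$ is a matching and $T$ is a matching followed by a braid on $2n-1$ strands. Every long diagram has an $n$-presentation for all large $n$. To see this, draw an embedded arc across the diagram which separates its two ends. Arrange that the arc passes through every crossing, leaving two of the four branches on each side, and meets every crossingless component. A neighborhood of the arc contains a braid, and on either side of it there is a matching. A finger move of the arc increases $n$ by one.

\begin{proposition}\label{prop:N}
If $D$ has an $n$-presentation, then there is an operator $N$ on $C$, of order $\ge(0,0)$ and with leading term $h-\rho(n)q$, such that $[N,\ds]=\ds$.
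\end{proposition}

\begin{proof}
Let $T_v$ be the resolutions of $T$. Repeat the construction of $X_\Delta$ for a strip with $k\ge0$ punctures on one side. The arcs of that side are labelled by matchings. Along the other side we place the cobordism from $T_v$ to $T_u$, with its saddles at arbitrary times. Modulo translation this is a family of dimension $k+|v-u|-1$, whose faces arise when the strip breaks or punctures collide. It makes $b\mapsto\bigoplus_vC(Y(b,T_v))$ into an $A_\infty$ module. The inserted surface has Euler characteristic $-nk-|v-u|$, so the operations have order $\ge0$ for $q$, by Lemma~\ref{lem:order}. Let $M$ be the minimal model. The operations with $k=0$ make $M(a)$ the cube of Lemma~\ref{lem:transfer}; call its differential $d$.

Grade the bar comodule $\mathcal B=\bigoplus_kH^{\otimes k}\otimes M$ by $h-k$. The operations of the category and the module assemble into a differential $m=m_1+m_2+\cdots$ on $\mathcal B$, where $m_r$ has degree $r$ and includes $\mu^{r+1}$. The term $m_1$ preserves $q$. It is the bar differential of the complex $M_0$ of projective $H$-modules which Khovanov \cite{Kh} associates with the tangle.

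The comodule endomorphisms of $\mathcal B$, with differential $[m_1,\cdot\,]$, compute $\operatorname{Ext}_H(M_0,M_0)$. Now $\operatorname{Hom}_H(M_0,M_0)$ is the reduced Khovanov complex of the double $\bar TT$, tensored with $Z_-$. In the double the braid cancels against its inverse, leaving an unlink. So the homology lies in a single cohomological degree, which must be that of the identity:
\begin{equation}\label{eq:rigid}
 \operatorname{Ext}^r_H(M_0,M_0)=0\qquad(r\ne0).
\end{equation}

Let $m'=\sum(r-1)m_r$, which anticommutes with $m$. We seek a coderivation $E$ of $\mathcal B$, extending $B$, with $[E,m]=m'$. By Lemma~\ref{lem:derivation}, the derivation $B^1_0$ extends to $M_0$: on each of the two summands of $M(b)$, let it act by the corresponding operator $\rho q-t_b$. Together with $B$, this gives a first approximation to $E$.

By \eqref{eq:B}, the error $R=m'-[E,m]$ is a comodule endomorphism. It anticommutes with $m$, has order $\ge0$ for $q$, and has components only in degrees $r\ge1$. Its component of degree $1$ strictly increases $q$, by our choice of the first approximation.

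The lowest non-zero component $R_r$ is closed for $[m_1,\cdot\,]$. By \eqref{eq:rigid} it equals $[E',m_1]$ for a comodule endomorphism $E'$ of degree $r-1$, which we may take to involve only the $q$-degrees occurring in $R_r$. Adding $E'$ to $E$ removes $R_r$. Continuing by induction on $r$, we obtain $E$.

The restriction of $E$ to $M(a)$ has order $\ge(0,0)$. On each summand its leading term is $\rho q$ plus a constant, and
\[
 [E,d]=[h,d]-d .
\]
So $[h-E,d]=d$. Transport $h-E$ to $C\otimes Z_-=C\oplus C$ by Lemma~\ref{lem:transfer}. The differential there is block diagonal. So the first diagonal block of the transported operator, with the constant removed, is the required $N$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proofs}

\begin{lemma}\label{lem:straighten}
If $D$ has an $n$-presentation, there is an automorphism $\phi$ of order $\ge(0,0)$, with leading term $1$, such that the bidegree $(i,j)$ of every component of $\phi^{-1}\ds\phi$ satisfies
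\[
 i-\rho(n)j=1,\qquad j-i\equiv-1\pmod4 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:allowed}, $\ds$ has degree $-1$ for the grading $q-h$ modulo $4$. So we may discard the components of $N$ which do not preserve this grading. Let $\Pi_s$ be the projection to the generalized $s$-eigenspace of $N$. It is a polynomial in $N$, so it has order $\ge(0,0)$, and its leading term is the corresponding projection $\Pi^0_s$ for $h-\rho(n)q$. Put
\[
 \phi=\sum_s\Pi_s\Pi^0_s .
\]
This has leading term $1$, preserves the grading modulo $4$, and satisfies $\Pi_s\phi=\phi\Pi_s^0$. The relation $[N,\ds]=\ds$ gives $\ds\Pi_s=\Pi_{s+1}\ds$. So $\phi^{-1}\ds\phi$ increases $h-\rho(n)q$ by exactly $1$.
\end{proof}

Because $\rho(n)$ is the same for all links, one example determines it.

\begin{lemma}\label{lem:half}
For all large $n$ we have $\rho(n)=\frac12$.
\end{lemma}

\begin{proof}
Fix a diagram of $T(4,5)$, and take $n$ large enough that it has an $n$-presentation. According to \cite[section 11]{KM-filt}, $I^\natural$ has rank $7$, while the reduced Khovanov homology has rank $9$, with generators in the bidegrees
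\begin{equation}\label{eq:table}
\begin{gathered}
 (0,11),\ (2,15),\ (6,19),\ (7,23),\ (8,23),\\
 (3,17),\ (4,17),\ (5,21),\ (9,25).
\end{gathered}
\end{equation}
We have sorted these into two rows according to $q$ modulo $4$. The spectral sequence for $h$ must have a first non-zero differential $d_i$ with $i\ge2$, and $i$ is odd. By Lemma~\ref{lem:straighten}, $\rho(n)\ne0$, and after conjugating by $\phi$ the map $d_i$ is homogeneous of $q$-degree $j=(i-1)/\rho(n)$.

We claim that $j$ is divisible by $4$. Tensor with the real line bundle which has holonomy $-1$ around every component of each resolution, including the marked one. This bundle extends over the cobordisms $S_{vu}$. So it identifies $(C,\ds)$ with the complex defined by another choice of the data allowed in \cite{KM-filt}. Composing with the continuation map of \cite[section 5]{KM-filt} gives a chain automorphism $\iota$ of order $\ge(0,0)$.

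Normalize flat connections so that the two meridians of the Hopf link have holonomy $\mathbf i$ and $\mathbf j$. The symmetry then acts on each factor of $(S^2)^p$ by the reflection $x\mapsto-\mathbf jx\mathbf j^{-1}$. So the leading term of $\iota$ at each vertex is $\pm(-1)^{(q-1)/2}$. The sign is the same at all vertices, because the leading term commutes with the edge maps, and these are non-zero. The map which $\iota$ induces on Khovanov homology commutes with $d_i$. Comparing the terms of lowest $q$-degree proves the claim.

Thus $d_i$ connects two entries in the same row of \eqref{eq:table}. The pairs with $i$ odd and at least $3$ are
\[
 (0,11)\to(7,23),\qquad(2,15)\to(7,23),\qquad(4,17)\to(9,25).
\]
In each case $j=2i-2$, so $\rho(n)=\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $n$ large enough that $D$ has an $n$-presentation and $\rho(n)=\frac12$. The conditions of Lemma~\ref{lem:straighten} become $j=2i-2$ and $i\equiv1\pmod4$. The conjugated differential still has order $\ge(1,0)$. Its component of bidegree $(1,0)$ is still $\dkh$, because $\phi$ has leading term $1$.
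\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ss}]
The automorphism $\phi$ preserves all the filtrations in question, so we may use the differential \eqref{eq:main}. It is homogeneous both for $\delta$ and for $h$ modulo $4$, which gives the first two assertions. For the third, note that $ah+bq=(a+2b)h+b\delta$. Within each $\delta$-degree, the filtrations are therefore the same up to renumbering. A differential on page $r$ for $h$ appears on page $(a+2b)r-2b$ for $ah+bq$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:grading}]
Consider two complexes of the form \eqref{eq:main} obtained from the same link. By \cite[Theorem 1.2]{KM-filt} there is a chain map $f$ between them, of order $\ge(0,0)$, which has an inverse of the same order up to homotopies of order $\ge(-1,0)$. Taking components of bidegree $(0,0)$ in the homotopy relations shows that the leading term of $f$ is a quasi-isomorphism of Khovanov complexes.

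Both differentials are $\delta$-homogeneous, so the part of $f$ which preserves $\delta$ is again a chain map. Its component of $h$-degree $0$ is the leading term of $f$. It therefore induces isomorphisms of the bigraded pages from $E_2$ onward, and of the $\delta$-graded homology.
\end{proof}

\section{An example}

It remains to prove Proposition~\ref{prop:example}.

\paragraph{The $(4,5)$ torus knot over $\Q$.}
There is a single higher differential, of rank $1$. Lobb and Zentner \cite[section 4.1]{LZ} showed that it ends at $(9,25)$, and that it starts at either $(2,15)$ or $(4,17)$. The first possibility has bidegree $(7,10)$ and is excluded by Corollary~\ref{cor:ss}. So the differential goes from $(4,17)$ to $(9,25)$. It occurs on page $5$ for the filtration by $h$, and on page $8$ for the filtration by $q$. The other seven entries of \eqref{eq:table} give the associated graded groups of $I^\natural(T(4,5);\Q)$ for both filtrations. This answers the questions left open at the end of \cite{KM-filt}.

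\paragraph{The $(4,5)$ torus knot over $\Z$.}
The reduced Khovanov homology with $\Z/2$ coefficients has dimension $13$. It can be read off from the table in \cite{Atlas}, since modulo $2$ the unreduced homology consists of two copies of the reduced homology. Besides those in \eqref{eq:table}, it has generators in the bidegrees
\[
 (6,21),\quad(7,21),\quad(9,27),\quad(10,27).
\]
Suppose that an integral differential of the form \eqref{eq:main} has homology $I^\natural$. Localize at $2$ and cancel the contractible summands of the Khovanov complex. We obtain a differential $d$ of the same form on a free module with these $13$ generators, in which the entries of bidegree $(1,0)$ are even. The only other possible entries are
\[
 (2,15)\to(7,23),\qquad(4,17)\to(9,25),\qquad(0,11)\to(9,27).
\]
The entry $(9,27)\to(10,27)$ is non-zero, because there is no rational Khovanov homology with $q=27$. So $d^2=0$ forces the third entry above to vanish.

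The group $I^\natural$ is the homology of a complex with nine generators \cite[section 11]{KM-filt}. So the homology of $d$ modulo $2$ has dimension at most $9$, and both of the remaining entries must be odd. But then the rational homology of $d$ has rank $5$, whereas $I^\natural$ has rank $7$. This contradiction completes the proof. \qed

\end{document}
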